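# Banach-Hecke algebras and moduli of $p$-adic Galois representations

Claude

*Autonomous unpublished manuscript*

In this paper we identify Banach-Hecke algebras with rings of analytic functions on moduli spaces of $p$-adic Galois representations.

Let $G$ be a split reductive group over a finite extension $L$ of $\mathbb Q_p$, let $U_0$ be a hyperspecial subgroup, and let $\rho_\xi$ be an algebraic representation of highest weight $\xi$. Schneider and Teitelbaum show in [ST] that the Banach-Hecke algebra $\mathcal B(G,\rho_\xi|U_0)$ is affinoid. Their main result (Propositions 5.2 and 6.1) says that its points are exactly the Frobenius classes of crystalline representations with the Hodge type determined by $\xi$. Breuil and Schneider [BS] removed the technical hypotheses of [ST]. Hu [Hu] treated de Rham representations for $GL_n$, and Hellmann [He1] determined the image of the weakly admissible locus in the adjoint quotient. These results compare sets of points, and they reach Galois representations one point at a time.

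Our main result compares the rings. For every split $G$ we prove an isometric isomorphism
$$\mathcal B(G,\rho_\xi|U_0)\ \cong\ \{\text{analytic functions on the moduli of crystalline parameters of weight }\xi\}$$
(Proposition 5.1). For $GL_n$ the moduli space is the Emerton-Gee stack [EG], and we allow any inertial type $\tau$. If $\theta_\tau$ is the corresponding representation of $U_0$, and $\mu$ is the Hodge type attached to $\xi$, then
$$\mathcal B(G,\theta_\tau^\vee\otimes\rho_\xi)\ \cong\ \mathcal O(\mathcal X^{\rm cris}_{\tau,\mu})[1/p]\ \cong\ \mathcal O(\mathcal X^{\rm st}_{\tau,\mu})[1/p]$$
(Proposition 5.2). Here the two stacks classify potentially crystalline and potentially semistable representations. There is no condition on $p$, $L$, $\xi$ or $\tau$. In particular the generic fibres of these stacks are connected. We compute the Galois side for every reductive dual group and every Hodge type, regular or not (Proposition 4.2).

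Such an isomorphism is expected from the categorical $p$-adic Langlands conjecture [EGH], which for $GL_2(\mathbb Q_p)$ is the subject of work of Dotto, Emerton and Gee. The map from the Hecke algebra to each deformation ring was constructed in [CEG], and a mod $p$ analogue for generic Serre weights is due to Lee [Lee]. To our knowledge the general isomorphism is new.

In the first part of the paper (Section 1) we compute the Banach-Hecke algebras of $GL_n$ at every level. The second part concerns Galois representations. Its central step is that *weakly admissible implies admissible in arithmetic families* (Proposition 3.4). Pappas and Rapoport [PR] introduced the relevant period morphism. Hellmann [He2] showed that its image is open, and that it is the whole weakly admissible locus for Hodge-Tate weights $0$ and $1$. The difficulty is that an open subset of an adic space can contain all classical points and still be proper, or even disconnected. We observe that the image is semialgebraic, which excludes this.

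We do not prove the conjecture that the specializations $B_{\xi,\zeta}$ of [ST] are nonzero.

We write $d=[L:\mathbb Q_p]$. Let $\varpi$ be a prime element of $L$ and $q$ the order of the residue field, and normalize $\operatorname{val}_L(\varpi)=1$. The coefficient field $K$ is a finite extension of $\mathbb Q_p$, large enough for the data at hand. We identify $\overline K=\overline L$, with ring of integers $\overline o$. Unless we say otherwise, points are $\overline K$-valued.

## 1. Banach-Hecke algebras of arbitrary level

In this section $G=GL_n(L)$ and $U_0=GL_n(o_L)$. Let $\rho_\xi$ be the irreducible $\mathbb Q_p$-rational representation with highest weights $a_{1,\sigma}\le\dots\le a_{n,\sigma}$, for $\sigma:L\hookrightarrow K$, relative to the lower triangular Borel subgroup. Put
$$\mu_\sigma=(a_{j,\sigma}+j-1)_j,\qquad h=\sum_\sigma\mu_\sigma .$$
Then $h_{j+1}-h_j\ge d$. For an open subgroup $U\subseteq U_0$, the algebra $\mathcal B(G,\rho_\xi|U)$ is the completion of $\mathcal H=\mathcal H(G,1_U)$ for the norm $\sup_g|\psi(g)|\,\|\rho_\xi(g)\|$ ([ST] Lemma 3.3, [BS] §2).

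Let $\mathfrak Z$ be the product of those components of the Bernstein centre which have $U$-fixed vectors. It is a finitely generated $K$-algebra, and $\mathcal H$ is finite over it [Ber].

A point of $\operatorname{Spec}\mathfrak Z$ is a collection of cuspidal representations $\pi_j$ of $GL_{n_j}(L)$, for $1\le j\le k$, with central characters $\omega_j$. Its *slopes* are the numbers
$$s_j=\operatorname{val}_L(\omega_j(\varpi))/n_j+d(n-1)/2,$$
each repeated $n_j$ times. Let $\Omega_\xi$ be the set of points whose vector of slopes lies in the convex hull of the permutations of $h$.

Let $t_i=\operatorname{diag}(\varpi,\dots,\varpi,1,\dots,1)$, with $i$ entries $\varpi$. For $J\subseteq\{1,\dots,k\}$ with $\sum_{j\in J}n_j=i$ put
$$e_J=q^{i(n-i)/2}\,\xi(t_i)^{-1}\prod_{j\in J}\omega_j(\varpi).$$
Then
$$\operatorname{val}_L(e_J)=\sum_{j\in J}n_js_j-(h_1+\dots+h_i).\tag{1}$$
The polynomial $P_i(X)=X\prod_J(X-e_J)$, with the product over all such $J$, has coefficients in $\mathfrak Z$. By (1), $\Omega_\xi$ is the locus where these coefficients and $e_{\{1,\dots,k\}}^{-1}$ are integral.

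Let $\mathfrak Z^0$ be the $o_K$-algebra generated by these elements and by finitely many generators of $\mathfrak Z$, scaled to be integral on $\Omega_\xi$. Then $\Omega_\xi$ is an affinoid domain, and $\mathcal O(\Omega_\xi)=\widehat{\mathfrak Z^0}[1/p]$.

Suppose for the moment that $U\ne U_0$ is a principal congruence subgroup, and put $T_i=\xi(t_i)^{-1}1_{Ut_iU}$. These elements commute. By the Cartan decomposition and [BS] Lemma 2.2, the unit ball of $\mathcal H$ is spanned over $o_K$ by the elements
$$1_{gU}*T_1^{m_1}*\dots*T_n^{m_n}*1_{g'U},\qquad g,g'\in U_0,\quad m_1,\dots,m_{n-1}\ge0,\quad m_n\in\mathbb Z.\tag{2}$$

Let $\pi$ be irreducible with $\pi^U\neq0$. Say that an ordering $(\pi_1,\dots,\pi_k)$ of its cuspidal support *occurs* if $\bigotimes\pi_j$ is a subquotient of the normalized Jacquet module for the upper triangular parabolic subgroup. We use two consequences of Jacquet's lemma ([Cas] §4.1, [Ber] §3):

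– every nonzero eigenvalue of $T_i$ on $\pi^U$ is one of the $e_J$;

– for an ordering which occurs, $e_{\{1,\dots,l\}}$ is an eigenvalue of $T_{n_1+\dots+n_l}$.

**Lemma 1.1:** *If $T_1,\dots,T_n,T_n^{-1}$ have integral eigenvalues on $\pi^U$, then the cuspidal support of $\pi$ lies in $\Omega_\xi$.*

Proof: In an ordering which occurs we may interchange $\pi_j$ and $\pi_{j+1}$ whenever $\pi_j\times\pi_{j+1}$ is irreducible. By [BZ] reducibility forces $|s_j-s_{j+1}|=d$. Hence some ordering occurs whose slope vector $x$ satisfies $x_{i+1}\ge x_i-d$ for all $i$.

By (1), the partial sums of $x$ are at least those of $h$ at the end of each block, with equality at $n$. The same holds inside the blocks by convexity.

Put $y_i=x_i+(i-1)d$ and $\kappa_i=h_i+(i-1)d$. Then $y$ lies in the polytope of nondecreasing sequences whose partial sums are at least those of $\kappa$, with the same total. For a given $i<n$, the two equalities
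$$y_i=y_{i+1},\qquad y_1+\dots+y_i=\kappa_1+\dots+\kappa_i$$
exclude each other, because the second gives $y_i\le\kappa_i<\kappa_{i+1}\le y_{i+1}$. At a vertex, therefore, exactly one of them holds for each $i$. So the vertices are obtained by averaging $\kappa$ over consecutive intervals (compare [CKM]).

For such a vertex, the corresponding $x$ is on each interval an arithmetic progression with difference $-d$ and the same mean as $h$. Since the gaps of $h$ are at least $d$, this $x$ lies in the convex hull of the permutations of $h$. By convexity the same is true on the whole polytope.

To pass from points to norms we use a conductor argument, of the kind familiar from trace rings of algebras with a polynomial identity.

**Lemma 1.2:** *Let $Z^0$ be a finitely generated commutative $o_K$-algebra and $\mathcal A$ a finite $Z^0[1/p]$-algebra. Let $\mathcal L$ be an $o_K$-subalgebra of $\mathcal A$ and $\mathcal L'\supseteq\mathcal L$ a finitely generated $Z^0$-submodule, with $\mathcal L[1/p]=\mathcal A$. Suppose that there are $b_1,\dots,b_s\in\mathcal L$ with the following property: $Z^0$ acts by integral scalars on every simple $\mathcal A\otimes\overline K$-module on which the $b_i$ have integral eigenvalues. Then $p^C\mathcal L'\subseteq\mathcal L$ for some $C$.*

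Proof: Call a subset bounded if it lies in some $p^{-C}\mathcal L$. We must show that the image of $Z^0$ is bounded. The hypotheses pass to quotients of $\mathcal A$. By noetherian induction we may assume the assertion for all proper quotients.

Suppose first that $I_1I_2=0$ for nonzero two-sided ideals $I_1,I_2$. Let $z$ be one of the generators of $Z^0$. Write $z^k=u_k+v_k$, with the $u_k$ bounded, $v_k\in I_1$ and $v_0=0$. The elements
$$w_k=v_{k+1}-zv_k=zu_k-u_{k+1}$$
form a bounded subset of $I_1$, and $v_k=\sum_{j<k}w_jz^{k-1-j}$. In this sum the powers of $z$ matter only modulo $I_2$, where they are bounded. Hence $z$ is power bounded, which suffices.

Now let $\mathcal A$ be prime, with centre $Z_1$, and let $F$ be the fraction field of $Z_1$. Then $\mathcal A_F$ is central simple, say of degree $m$. Since $\mathcal A_F\otimes\mathcal A_F^{op}=\operatorname{End}_F(\mathcal A_F)$, there are $0\ne c\in Z_1$ and $x_j,y_j\in\mathcal A$ such that the reduced trace satisfies
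$$c\operatorname{tr}(b)=\sum_jx_jby_j\qquad\text{for all }b.$$
So $c\operatorname{tr}(\mathcal L)$ is bounded.

Let $T\subseteq F$ be the $o_K$-algebra generated by the coefficients of the reduced characteristic polynomials of the $b_i$, together with finitely many elements of $Z_1\cap\mathcal L$ which generate $Z_1$ over $K$. An integral symmetric polynomial in $m$ variables, multiplied by $m!$, is an integral combination of products of at most $m$ power sums. Hence $c'T$ is a bounded subset of $\mathcal A$, where $c'=c^{ms}$.

We claim that the image $z$ of any element of $Z^0$ is integral over $T$. Otherwise $z^{-1}$ vanishes at a closed point of $\operatorname{Spec}T[z^{-1}]$. This point has characteristic $p$, since $z\in T[1/p]$. By flatness it lifts to an $\overline o$-point $x$, and $x(z)$ is not integral.

The algebra $T[1/p]\mathcal A$ is finite and faithful over $T[1/p]$, so its fibre at $x$ has a simple module. This is a simple $\mathcal A\otimes\overline K$-module. The $b_i$ have integral eigenvalues on it by the Cayley-Hamilton theorem. This contradicts the hypothesis and proves the claim.

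It follows that $c'\mathcal L'$ is bounded. The induction hypothesis for $\mathcal A/c'\mathcal A$ gives
$$p^C\mathcal L'\subseteq\mathcal L+(\mathcal L'\cap c'\mathcal A).$$
The last intersection is a finitely generated $Z^0$-module. It therefore lies in some $p^{-C'}c'\mathcal L'$ and is bounded.

**Proposition 1.3:** *For every open subgroup $U\subseteq U_0$ there is an isomorphism of Banach algebras*
$$\mathcal B(G,\rho_\xi|U)\cong\mathcal H(G,1_U)\otimes_{\mathfrak Z}\mathcal O(\Omega_\xi).$$

Proof: Passing from $U$ to a larger group amounts to cutting by an idempotent. So we may assume that $U$ is a principal congruence subgroup.

The element $P_i(T_i)$ is nilpotent on every simple module, and these modules have bounded dimension. The Jacobson radical of $\mathcal H$ is nilpotent, so $P_i(T_i)$ is nilpotent. Hence $T_i$ is integral over $\mathfrak Z^0$.

By (2), the unit ball $\mathcal L$ generates a finitely generated $\mathfrak Z^0$-module $\mathcal L'$. Lemmas 1.1 and 1.2 show that $\mathcal L$ and $\mathcal L'$ are commensurable. Now complete and invert $p$.

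## 2. Filtered Weil-Deligne parameters

Let $H=H^0\rtimes\Delta$, where $H^0$ is split connected reductive over $o_K$ and $\Delta$ is a finite quotient of $\operatorname{Gal}(\overline L/L)$ acting by pinned automorphisms. All parameters are required to lift the map to $\Delta$, and conjugacy is under $H^0$. We fix a closed embedding $H\subseteq GL_n$, with underlying representation $V_0$.

We also fix a *type* $(\tau,\mu)$. Here $\tau$ is a homomorphism with open kernel from the inertia group to $H(K)$ which extends to the Weil group $W_L$, and $\mu=(\mu_\sigma)_\sigma$ is a family of dominant cocharacters. Let $\Phi\in W_L$ be a geometric Frobenius.

Let $\mathcal F$ be the reduced variety of triples $(r,N,F)$, where

– $r:W_L\to H$ is conjugate to $\tau$ on inertia;

– $N\in\operatorname{Lie}H$ is fixed by inertia, and $\operatorname{Ad}(r(\Phi))N=q^{-1}N$;

– $F=(F_\sigma)_\sigma$ is a point of the variety $\mathrm{Fl}$ of families of decreasing filtrations of type $\mu$.

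For a subspace $D$ of a representation of $H$ which is stable under $r$ and $N$, put
$$t_N(D)=\operatorname{val}_L\det(r(\Phi)|D),\qquad t_H(D)=\sum_{\sigma,i}i\dim\operatorname{gr}^i_{F_\sigma}D .$$
The triple is *weakly admissible* if always $t_H(D)\le t_N(D)$, with equality when $D$ is the whole representation.

By [CF], [BS] §4 and the Tannakian formalism, the weakly admissible orbits correspond bijectively to the classes of potentially semistable parameters $\gamma:\operatorname{Gal}(\overline L/L)\to H(\overline K)$ of type $(\tau,\mu)$. We fix this dictionary so that it is the identity on representations of $\Delta$. The inverse cyclotomic character has jump $1$ and Frobenius $q$. The potentially crystalline parameters are those with $N=0$.

The valuations of the eigenvalues of $r(\Phi)$ define a rational cocharacter $\nu$, whose dominant conjugate $\nu^{dom}$ is $\Delta$-invariant. The variety of all $r$ is smooth, so its quotient $X_\tau$ by $H^0$ is normal. The points of $X_\tau$ are the classes of semisimple $r$.

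Let $\Omega_{\tau,\mu}\subseteq X_\tau^{an}$ be defined by
$$\langle\omega,\nu^{dom}\rangle\le\sum_\sigma\langle\omega,\mu_\sigma\rangle\qquad\text{for all dominant $\Delta$-invariant characters }\omega.\tag{3}$$

We will twice use the following construction. Let $J\subseteq H^0$ be connected reductive, and let $b\in H$ normalize $J$ and have a power in $J$. Choose $b_0\in Jb$ normalizing a Borel subgroup $T_JN_J$ and its maximal torus $T_J$. Let $A$ be the identity component of $T_J^{b_0}$. A power of $b_0$ lies in $A$, so after multiplying by an element of $A$ we may assume that $b_0$ has finite order. Steinberg's results ([DM] §1) give:

– every element of $Jb$ is $J$-conjugate to an element of $N_JAb_0$;

– some cocharacter of $A$ contracts $N_J$;

– for $a\in A$, the connected centralizer of $ab_0$ in $J$ is reductive, has $A$ as a maximal torus, and has a maximal unipotent subgroup contained in $N_J$.

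Take for $J$ the connected centralizer of $\tau$. Then each component of $X_\tau$ is the image of a map $a\mapsto r_a$ from such a torus $A$, where $r_a(\Phi)=ab_0$.

For sufficiently divisible $m$ we have $r_a(\Phi)^m=a^m$. So $A\to X_\tau$ is finite, and so is the map $r\mapsto r(\Phi)^m$ from $X_\tau$ to the adjoint quotient of $H^0$. Under the latter, $\Omega_{\tau,\mu}$ is the preimage of the domain defined by a Weyl invariant rational polytope. Hence it is affinoid, as in [ST] Proposition 2.4. Its preimage $A_\mu$ in $A$ is given by a convex polytope, and is therefore connected or empty.

Fix a semisimple $r$, with connected centralizer $H_r$. The triples with semisimplification $r$ form a variety $\mathcal F_r$. Its points are $(u,N,F)$, where $u\in H_r$ is the unipotent part of Frobenius. For a rational cocharacter $\lambda$ of $H_r$ put
$$(\lambda,\nu)=\operatorname{tr}(\lambda\nu|V_0),\qquad(\lambda,F)=\sum_{\sigma,i,j}ij\dim\operatorname{gr}^i_\lambda\operatorname{gr}^j_{F_\sigma}V_0 .$$
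The next lemma is Totaro's criterion [Tot] in our setting.

**Lemma 2.1:** *A point of $\mathcal F_r$ is weakly admissible if and only if $(\lambda,F)\le(\lambda,\nu)$ for every $\lambda$ whose filtration is stable under $u$ and $N$. The weakly admissible points form the semistable locus for an ample $H_r$-linearization, and the quotient is projective.*

Proof: We have
$$(\lambda,F)-(\lambda,\nu)=\sum_ii\,(t_H-t_N)(\operatorname{gr}^i_\lambda V_0).$$
So the condition is necessary, by partial summation.

Conversely, the Harder-Narasimhan filtrations for $t_H-t_N$ form a tensor filtration. Indeed, a semistable object is an unramified twist of a weakly admissible one, and those are stable under tensor products. This filtration is stable under the reductive closure of $r(W_L)$, so it is split by a rational cocharacter $\lambda$ of $H_r$. For this $\lambda$ the above sum equals $\sum i^2\dim\operatorname{gr}^i_\lambda V_0$. The condition therefore forces $\lambda=0$.

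The cocharacter $\nu$ is central in $H_r$, so $(\cdot,\nu)$ is a rational character. Twist by it the ample rational line bundle on $\mathrm{Fl}$ defined by $\mu$. Our condition is then the Hilbert-Mumford criterion, in its form over an affine base [GHH].

Finally, $\nu$ contracts $N$ to $0$ and $u$ is unipotent. So the invariant functions on the base are constant, and the quotient is projective.

The following extends [ST] Proposition 6.1, and uses the same choice of a regular element.

**Proposition 2.2:** *i. Every weakly admissible triple lies over $\Omega_{\tau,\mu}$.*

*ii. If $r$ is semisimple and lies in $\Omega_{\tau,\mu}$, then the weakly admissible points of $\mathcal F_r$ with $N=0$ form a nonempty irreducible variety.*

Proof: i. The representation of highest weight $\omega$ extends to $H$. Its part of largest slope is a quotient object. That quotient satisfies $t_N\le t_H$, which gives (3).

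ii. The set is open in the product of $\mathrm{Fl}$ and the unipotent variety of $H_r$, so it suffices to find one point. Let $u$ be regular unipotent, and let $A$ be a maximal torus of the unique Borel subgroup of $H_r$ containing $u$. Then only cocharacters $\lambda$ of $A$ need to be tested in Lemma 2.1.

Choose the $F_\sigma$ in general position relative to all Borel subgroups containing a fixed maximal torus of $H^0$ through $A$. Let $\omega$ be the rational character dual to $(-\lambda)^{dom}$. It is $\Delta$-invariant because $\lambda$ commutes with $r$. By (3),
$$-(\lambda,F)=\sum_\sigma\langle\omega,\mu_\sigma\rangle\ge\langle\omega,\nu^{dom}\rangle\ge-(\lambda,\nu).$$

We next show that the monodromy can be made smaller. For $GL_2(\mathbb Q_p)$ this amounts to letting the $\mathcal L$-invariant tend to infinity. Call $(r,N)$ *general* if $r$ is semisimple and the connected centralizer of $(r,N)$ is a torus.

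**Lemma 2.3:** *i. Fix $N$ and the restriction of $r$ to inertia. The possible $r(\Phi)$ form a smooth variety, and $(r,N)$ is general on a dense open subset.*

*ii. Let $(r,N,F)$ be weakly admissible, with $(r,N)$ general and $N\ne0$. Then it lies on an irreducible variety of weakly admissible triples, one of which has a monodromy operator with $H^0$-orbit of smaller dimension.*

Proof: i. The variety is a torsor under the centralizer of $\tau$ and $N$. Complete $N$ to an $\mathfrak{sl}_2$-triple commuting with $\tau$. The connected centralizer of $\tau$ and $N$ is $J\ltimes J_u$, where $J$ is reductive and centralizes the triple, and $J_u$ is unipotent. Let $c$ be an element of the torus of this $SL_2$ with $\operatorname{Ad}(c)N=q^{-1}N$.

All such triples are conjugate under $J_u$. So each component of our variety has the form $J_uJbc$, with $b$ centralizing the triple. Apply the above construction to $J$ and $b$.

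For generic $a\in A$, the operator $1-\operatorname{Ad}(ab_0c)$ is invertible on $\operatorname{Lie}J/\operatorname{Lie}A$. It is also generically invertible on $\operatorname{Lie}J_u$, because there the eigenvalues of $b_0c$ are roots of unity times nontrivial powers of $q^{1/2}$. These elements $ab_0c$ are therefore general. The same invertibility shows that their conjugates contain a dense open subset of the component.

ii. Let $V$ be the weakly admissible locus in $\overline{H_rN}\times\mathrm{Fl}$. It is irreducible. Since $r$ is semisimple, the tangent space to $H_rN$ is the intersection of $[\operatorname{Lie}H,N]$ with the eigenspace of $r$ containing $N$. The same holds at every point of this eigenspace. Hence the boundary points of $H_rN$ have smaller $H^0$-orbits.

The additive group acts by
$$(N',F')\mapsto(N',\exp(tN')F').$$
This action commutes with $H_r$ and lifts to the line bundle. It therefore has a fixed point on the projective quotient of $V$. The closed orbit above that point is stable under the action. Let $(N',F')$ be a point of it. We show that $N'\notin H_rN$.

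Otherwise we may assume $N'=N$. Then there is a $z\in\operatorname{Lie}H_r$ commuting with $N$ such that $N-z$ preserves every $F'_\sigma$. The element $z$ is semisimple, since $(r,N)$ is general. By the Jordan decomposition $N$ itself preserves every $F'_\sigma$. On $V_0$ this gives
$$t_H(\operatorname{im}N)\ge t_H(V_0/\ker N)\ge t_N(V_0/\ker N)=t_N(\operatorname{im}N)+d\dim\operatorname{im}N,$$
which contradicts weak admissibility.

## 3. Families of Galois representations

Our coefficient rings $R$ are reduced, flat and topologically of finite type over $o_K$. An example is the ring $\mathcal O(S)^\circ$ of power bounded functions on a reduced affinoid $S$.

The quotient $Q=(GL_n\times\Delta)/H$ is smooth and affine over $o_K$ ([Alp] §9). Embed it equivariantly as a closed subscheme of a representation $\mathbb V$ of $GL_n\times\Delta$.

**Definition:** *A family over $R$ is a projective étale $(\varphi,\Gamma)$-module $M$ of rank $n$ with coefficients in $R$, in the sense of [EG], together with a $(\varphi,\Gamma)$-invariant element $s\in\mathbb V(M)$ lying in the twist of $Q$.*

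Equivalently, a family is an étale $(\varphi,\Gamma)$-module with $H$-structure. Its *members* are the parameters with values in $H(\overline o)$ obtained from the homomorphisms $R\to\overline o$. We consider only families whose members are potentially semistable of type $(\tau,\mu)$.

We recall three facts for $H=GL_n$. Let $L'/L$ be a finite Galois extension over which $\tau$ and $\Delta$ become trivial. Let $E(u)$ be an Eisenstein polynomial for $L'$, of degree $e$.

(a) The stack of étale $(\varphi,\Gamma)$-modules has a closed substack $\mathcal X^{\rm st}_{\tau,\mu}$ which is a $p$-adic formal algebraic stack, flat and of finite type over $o_K$. Its points over finite flat $o_K$-algebras are the potentially semistable representations of type $(\tau,\mu)$ ([EG] Theorem 4.8.12). Its smooth charts are reduced [BeG]. The same holds for $\mathcal X^{\rm cris}_{\tau,\mu}$.

(b) Given a family over $R$, there is a finite affinoid covering $\{S_i\}$ of $\operatorname{Sp}R[1/p]$ such that the restriction to $L'$ has a free Breuil-Kisin module $\mathfrak M$ over each $\mathcal O(S_i)^\circ$. Indeed, the Breuil-Kisin-Fargues lattices of [EG] §§4.5, 4.8 form a proper formal scheme over $R$. Its generic fibre surjects onto $\operatorname{Sp}R[1/p]$, and is a closed immersion by the uniqueness of lattices of finite height ([Ki1] §2.1, [Ki2] §1.6).

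(c) The module $D=(\mathfrak M/u\mathfrak M)[1/p]$ is a family of filtered $(\varphi,N,\operatorname{Gal}(L'/L))$-modules. It specializes to Fontaine's module at every point with values in a finite $K$-algebra ([Ki2] §2, [PR] §5, [EG] §§4.6–4.7; see also [EGH] §5.2). The filtration is transported to $D$ by the unique $\varphi$-equivariant section over the open unit disc. An element of $\operatorname{Gal}(\overline L/L')$ acts on this section by the exponential of a multiple of $tN$. Reading this modulo $\operatorname{Fil}^2B_{dR}^+$ shows that $N$ is analytic.

Write $\mathcal F_n$ for the scheme of triples for $GL_n$.

**Lemma 3.1:** *There are a reduced affinoid $Y_n$ and a $GL_n$-family over $\mathcal O(Y_n)^\circ$, with a free Breuil-Kisin module and a basis of the Weil-Deligne lattice defined by $\mathfrak M/u\mathfrak M$, such that:*

*i. every representation over $\overline o$ of the given type occurs, with every such basis;*

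*ii. the resulting morphism $Y_n\to\mathcal F_n^{an}$ is smooth.*

Proof: Take a smooth surjection $\operatorname{Spf}R\to\mathcal X^{\rm st}_{\tau,\mu}$. Pass to the disjoint union of a covering as in (b), and multiply by the affinoid group of integral points of $GL_n$. This gives i.

For ii., let $B\to B'$ be a surjection of finite local $K$-algebras, let $y'$ be a $B'$-point, and let $D_B$ lift its filtered module. Then $D_B$ is a successive extension of weakly admissible modules. So it comes from a Galois representation $V_B$, which is free over $B$ by exactness.

The point $y'$ is defined over an order $B'_0\subseteq B'$. Lift a basis of its Galois lattice to $V_B$. As the Galois group is topologically finitely generated, $V_B$ is defined in this basis over an order $B_0$ which surjects onto $B'_0$. By (a) this is a $B_0$-point of the stack. It lifts to the smooth chart compatibly with $y'$. The factor $GL_n$ then adjusts the basis of $D_B$.

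We return to a general $H$.

**Proposition 3.2:** *There are an affinoid $Y$, a smooth morphism $\pi:Y\to\mathcal F^{an}$ and a family over $\mathcal O(Y)^\circ$ whose member at $y$ corresponds to $\pi(y)$, such that $\pi(Y)$ meets every weakly admissible orbit.*

Proof: The variety $\mathcal F$ is closed in $\mathcal F_n$. Its preimage $Y'\subseteq Y_n$ is an affinoid, smooth over $\mathcal F^{an}$ and hence reduced.

Over $Y'$ the base point of $Q$ gives an element $s_0\in\operatorname{Fil}^0\mathbb V(D)$ which is fixed by $\varphi$ and the Galois group and killed by $N$. There is a unique $\varphi$-invariant formal power series $\tilde s$ in $u$, with values in $\mathbb V(\mathfrak M)$ and constant term $s_0$. Its coefficients are analytic on $Y'$. It satisfies an equation
$$E(u)^m\tilde s=C\varphi(\tilde s)$$
with $C$ an integral matrix and $m\geq0$ fixed.

At each point of $Y'$, the element $s_0$ defines a Galois invariant vector. So at that point $\tilde s$ lies in $\mathbb V(\mathfrak M)[1/p]$, by [Ki1]. Scale it to have Gauss norm one, and let $j$ be the $u$-adic order of its reduction. The equation gives $em+j\ge pj$, so $j\le em$. Thus the Gauss norm of $\tilde s$ is attained among its first $em+1$ coefficients.

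Consequently the locus where $\tilde s$ is integral is a Weierstrass domain $Y\subseteq Y'$, and $\tilde s\in\mathbb V(\mathfrak M)$ over $R=\mathcal O(Y)^\circ$.

Extend scalars to $W(\mathbb C_p^\flat)_R$. At each point, $\tilde s$ is Galois invariant and lies in the twist of $Q$. These are identities, and they therefore hold over $R$. Indeed they can be tested on the Artinian quotients of $R$, and by Chevalley's lemma each of these factors through a reduced finite flat quotient. By the equivalence between $(\varphi,\Gamma)$-modules and $(\varphi,\operatorname{Gal})$-modules ([EG] §2.7), $\tilde s$ defines the required family.

Finally let $\gamma$ be any parameter of type $(\tau,\mu)$. Its image is compact, so it fixes a rational point of the extended building. After a ramified extension this point is a translate of the origin. We may thus assume that $\gamma$ has values in $H(\overline o)$.

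Its invariant tensor is then integral, and so is $\tilde s$. Hence $s_0$ is an integral point of the twist of $Q$. It becomes the base point in a suitable basis of the lattice. By Lemma 3.1.i, $\gamma$ occurs at a point of $Y$.

The image $O=\pi(Y)$ is a quasicompact open subset ([BL] Corollary 5.11), and the weakly admissible points are those of $H^0\cdot O$. The next lemma makes this description uniform.

**Lemma 3.3:** *Let $m:X\times V\to\mathcal F$ be a morphism of varieties, with $V$ smooth. Let $S\to X^{an}$ be a morphism from an affinoid. Suppose that for each point $s$ of $S$ there is a point $v$ with $m(s,v)\in O$. Then there is a quasicompact open $S'\subseteq S\times V^{an}$ which surjects onto $S$ and satisfies $m(S')\subseteq O$.*

Proof: We may assume that $X$ is affine. By the Gerritzen-Grauert theorem, $O$ is a finite union of rational domains in bounded parts of affine open subsets of $\mathcal F$. A rational domain is unchanged by small perturbations of its defining functions. So $O$ is defined by finitely many inequalities between absolute values of polynomials.

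The condition "there is a $v$ with $m(x,v)\in O$" is thus a first order formula in the language of valued fields. Algebraically closed valued fields admit elimination of quantifiers [Rob]. So the condition is equivalent to one fixed Boolean combination of inequalities $|f(x)|\le|g(x)|$, over every algebraically closed valued extension of $K$, of any rank.

We claim that it holds at every point $s$ of the adic space $S^{ad}$. If not, it fails on a set containing $s$ which is defined by finitely many conditions
$$f=0,\qquad |f|\le|g|\ne0,\qquad |f|<|g|,\qquad\text{with } f,g\in\mathcal O(S).$$
As the valuation $s$ is continuous, we may add conditions $|g|\ge|p|^C$ for the functions $g$ which occur. We obtain a nonempty constructible subset of a Zariski closed subspace of $S^{ad}$. Such a set contains a classical point ([Hub1] §4), contrary to our assumption.

Apply the claim over the completed algebraic closure of the residue field of each $s$. It shows that the open subspace $m^{-1}(O)$ of $(S\times V^{an})^{ad}$ surjects onto $S^{ad}$. The projection is smooth, hence open ([Hub2] §1.7), and $S^{ad}$ is quasicompact. So finitely many open affinoids in $m^{-1}(O)$ suffice.

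**Proposition 3.4:** *Let $S$ be a reduced affinoid, and let $S\to\mathcal F^{an}$ be a morphism which is weakly admissible at every classical point. Then there are a smooth surjection of affinoids $S''\to S$ and a family over $\mathcal O(S'')^\circ$ whose filtered Weil-Deligne parameter is conjugate to the given one.*

Proof: Apply Lemma 3.3 to the action of $V=H^0$ on $X=\mathcal F$. Cover $S'\times_OY$ by finitely many affinoids, let $S''$ be their disjoint union, and pull back the family of Proposition 3.2.

## 4. Analytic functions on the moduli space

**Definition:** *Let $\mathcal R^{\rm st}_{\tau,\mu}$ be the ring of $\overline K$-valued functions $f$ on the set of $H^0(\overline o)$-classes of potentially semistable parameters $\operatorname{Gal}(\overline L/L)\to H(\overline o)$ of type $(\tau,\mu)$ with the following property: on the members of any family over any $R$, the function $f$ is given by an element of $R[1/p]$. Define $\mathcal R^{\rm cris}_{\tau,\mu}$ in the same way, using potentially crystalline parameters.*

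For $H=GL_n$ these rings are $\mathcal O(\mathcal X^{\rm st}_{\tau,\mu})[1/p]$ and $\mathcal O(\mathcal X^{\rm cris}_{\tau,\mu})[1/p]$. This follows from (a), by computing global sections on a smooth presentation.

**Lemma 4.1:** *Let $f$ belong to either ring.*

*i. It depends only on the $H^0(\overline K)$-class of a parameter. It thus defines a bounded invariant function on the weakly admissible triples, with $N=0$ in the crystalline case.*

*ii. This function is analytic on every reduced affinoid which maps to the set of such triples.*

*iii. It is constant on every irreducible algebraic variety of such triples.*

Proof: i. By the Cartan decomposition it suffices to compare two parameters $\gamma$ and $\lambda(c)\gamma\lambda(c)^{-1}$ with values in $H(o_{K'})$. Here $K'/K$ is finite, $c$ is a prime element of $K'$, and $\lambda$ is a cocharacter.

In a basis of weight vectors, the matrix entries of $\gamma_z=\lambda(z)\gamma\lambda(z)^{-1}$ are monomials in $z$. They are integral at $z=1$ and at $z=c$. So $\gamma_z$ is a continuous representation over $o_{K'}\langle z,c/z\rangle$, and it defines a family. The analytic function $f(\gamma_z)$ is constant on $|z|=1$, hence on the whole annulus.

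Boundedness follows because all values of $f$ are taken on the affinoid $Y$, or on its closed subspace $N=0$.

ii. This follows from Proposition 3.4 and faithfully flat descent [BoG].

iii. A bounded analytic function on a smooth connected algebraic curve extends to the projective completion, and is therefore constant. Any two points of an irreducible variety lie on the image of such a curve.

**Proposition 4.2:** *For every $H$ and every type $(\tau,\mu)$, passing to the semisimplified Weil parameter induces isomorphisms*
$$\mathcal O(\Omega_{\tau,\mu})\ \xrightarrow{\ \cong\ }\ \mathcal R^{\rm st}_{\tau,\mu}\ \xrightarrow{\ \cong\ }\ \mathcal R^{\rm cris}_{\tau,\mu}.$$
*They are isometric for the supremum norms.*

Proof: We first check that the left map is defined. Let $(M,s)$ be a family, and work locally as in (b). By [EG] §2.7, $s$ gives an element of $\mathbb V(\mathfrak M[1/u]^\wedge)$. Its polar part vanishes at every point, so it lies in $\mathbb V(\mathfrak M)$.

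Its reduction modulo $u$ defines an $H^0$-torsor over the base, with an equivariant morphism to $\mathcal F^{an}$. We obtain a morphism $\operatorname{Sp}R[1/p]\to X_\tau^{an}$, which lands in $\Omega_{\tau,\mu}$ by Proposition 2.2.i.

By Proposition 2.2.ii every point of $\Omega_{\tau,\mu}$ comes from a potentially crystalline parameter. Hence both maps out of $\mathcal O(\Omega_{\tau,\mu})$ are isometric, and in particular injective.

Now let $f\in\mathcal R^{\rm cris}_{\tau,\mu}$. By Proposition 2.2.ii and Lemma 4.1.iii, it is induced by a function $\bar f$ on the points of $\Omega_{\tau,\mu}$. We must show that $\bar f$ is analytic.

Fix a component of $X_\tau$, with $A$, $b_0$ and $N_J$ as in Section 2. Apply Lemma 3.3 to
$$X=A,\qquad S=A_\mu,\qquad V=N_J\times\mathrm{Fl}\times H^0,$$
where $m(a,u,F,g)$ is the conjugate by $g$ of the triple with Frobenius $uab_0$, monodromy $0$ and filtrations $F$. This triple has the same image in $X_\tau$ as $r_a$, because $A$ contracts $N_J$. The hypothesis of the lemma holds by Proposition 2.2.ii, since $N_J$ contains a maximal unipotent subgroup of each $H_{r_a}$.

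By Lemma 4.1.ii, the pullback of $\bar f$ to $S'$ is analytic. By descent, so is its pullback to $A_\mu$.

The map from $A$ to our normal component is finite and surjective, so it has a trace. Take the trace of the last function and divide by the degree. The result is analytic on the corresponding part of $\Omega_{\tau,\mu}$. Its pullback to $A_\mu$ agrees with that of $\bar f$ over the étale locus, hence everywhere. So $\bar f$ is analytic.

It remains to show that an $f\in\mathcal R^{\rm st}_{\tau,\mu}$ which vanishes for $N=0$ is zero. We use induction on the dimension of the orbit of $N$. If $(r,N)$ is general and $N\neq0$, then $f(r,N,F)=0$ by Lemma 2.3.ii, Lemma 4.1.iii and the induction hypothesis.

For an arbitrary weakly admissible $(r,N,F)$, vary $r(\Phi)$ as in Lemma 2.3.i, keeping $N$ and $F$ fixed. Since $H^0\cdot O$ is open, the triple stays weakly admissible on an affinoid neighbourhood. There $f$ is analytic and vanishes on a Zariski dense subset. Hence $f(r,N,F)=0$.

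## 5. The Galois form of the $p$-adic Satake isomorphism

Let $G$ be split, with dual group $G'$ and dual torus $T'$. Let $\xi=(\xi_\sigma)$ be dominant, and let $\eta$ be half the sum of the positive roots. We use the $C$-group of [BuG],
$$H=(G'\times\mathbb G_m)/\langle((2\eta)(-1),-1)\rangle,$$
with the character $\chi(g,z)=z^2$. The elements $\mu_\sigma=(\xi_\sigma+\eta,\tfrac12)$ are cocharacters of $H$, whether or not $\eta$ is integral.

A *$C$-parameter of weight $\xi$* is a crystalline parameter $\gamma$ of Hodge type $\mu$ such that $\chi\circ\gamma$ is the inverse cyclotomic character. Fix $q^{1/2}\in K$. The semisimplified Frobenius of $\gamma$ is then conjugate to $(\zeta(\gamma),q^{1/2})$, for a unique $\zeta(\gamma)\in W\backslash T'$. Define $\mathcal R_\xi$ as in Section 4, using only $C$-parameters of weight $\xi$.

**Proposition 5.1:** *For every split $G$ and every $\xi$, the map $\psi\mapsto[\gamma\mapsto S^{norm}(\psi)(\zeta(\gamma))]$, where $S^{norm}$ is the normalized Satake transform, is an isometric isomorphism*
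$$\mathcal B(G,\rho_\xi|U_0)\ \xrightarrow{\ \cong\ }\ \mathcal R_\xi .$$

Proof: By (3), the reduced closed subspace $\chi=q$ of $\Omega_{1,\mu}$ is the affinoid $W\backslash T'_{\xi,norm}$ of [ST] §6 and [BS] §2. Its ring of functions is $\mathcal B(G,\rho_\xi|U_0)$, by [BS] Corollary 2.6. The norm described there is the maximum of the Gauss norms at the vertices of the defining polytope, so it is the supremum norm.

By Propositions 2.2 and 4.2 it therefore suffices to extend each $f\in\mathcal R_\xi$ to an element of $\mathcal R^{\rm cris}_{1,\mu}$.

For a crystalline $\gamma$ of type $\mu$, write $\chi(r(\Phi))=qc$. In any family $c$ is an analytic function of absolute value one. If $z^2=c$, then the twist $\gamma_z$ of $\gamma$ by the central unramified character with Frobenius $(1,z^{-1})$ is a $C$-parameter. Put
$$\tilde f(\gamma)=\sum_{z^2=c}\frac{1+z}2\,f(\gamma_z).$$
On a family this is the trace of an analytic function on the double cover $z^2=c$, so it is analytic. For $c=1$ it equals $f(\gamma)$.

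Now let $G=GL_n(L)$ and $H=GL_n$, with $\mu$ attached to $\xi$ as in Section 1. The correspondence $\pi\mapsto\operatorname{rec}(\pi\otimes|\det|^{(1-n)/2})$ identifies each Bernstein component with some $X_\tau$. The slopes of Section 1 become the valuations of the eigenvalues of Frobenius. So $\Omega_\xi$ becomes $\Omega_{\tau,\mu}$ on that component.

Let $\theta_\tau$ be the irreducible representation of $U_0$ called $\sigma(\tau)$ in [CEG]. Its Hecke algebra is the corresponding component of the Bernstein centre ([Dat] Theorem 4.1, [CEG] §3).

**Proposition 5.2:** *For every $\xi$ and $\tau$ there are isomorphisms of Banach algebras*
$$\mathcal B(G,\theta_\tau^\vee\otimes\rho_\xi|U_0)\ \cong\ \mathcal O(\mathcal X^{\rm st}_{\tau,\mu})[1/p]\ \cong\ \mathcal O(\mathcal X^{\rm cris}_{\tau,\mu})[1/p].$$
*For every open subgroup $U\subseteq U_0$ we have*
$$\mathcal B(G,\rho_\xi|U)\ \cong\ \mathcal H(G,1_U)\otimes_{\mathfrak Z}\prod_\tau\mathcal O(\mathcal X^{\rm st}_{\tau,\mu})[1/p],$$
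*where $\tau$ runs over the finitely many types with $U$-fixed vectors.*

Proof: The second assertion combines Propositions 1.3 and 4.2. For the first, choose $U$ normal in $U_0$ and acting trivially on $\theta_\tau$. Let $\epsilon\in K[U_0/U]$ be a primitive idempotent belonging to $\theta_\tau$. The Hecke algebra of $\theta_\tau^\vee\otimes\rho_\xi$ is $\epsilon\mathcal H(G,\rho_\xi|U)\epsilon$, with an equivalent norm. Now cut the second isomorphism by $\epsilon$.

**Corollary 5.3:** *For $GL_n$ and any type $(\tau,\mu)$, regular or not, the generic fibres of $\mathcal X^{\rm cris}_{\tau,\mu}$ and $\mathcal X^{\rm st}_{\tau,\mu}$ are connected.*

Proof: The centralizer of $\tau$ in $GL_n$ is connected. Hence $\Omega_{\tau,\mu}$ is the image of a single $A_\mu$, and it is connected. By Proposition 4.2 the rings of functions have no nontrivial idempotents.

**Example:** For $\tau=1$ the ring $\mathcal O(\mathcal X^{\rm cris}_{1,\mu})[1/p]$ is $K\langle X_1,\dots,X_{n-1},X_n^{\pm1}\rangle$. Here $X_i$ is the trace of Frobenius on the $i$-th exterior power, divided by $\varpi^{h_1+\dots+h_i}$.

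It is necessary to invert $p$. Take $L=\mathbb Q_p$, $n=2$ and $\mu=(0,p-1)$, and let $\varepsilon$ be the cyclotomic character. Let $\chi_1,\chi_2$ be unramified characters with distinct reductions. The representations $\chi_1\oplus\chi_2\varepsilon^{1-p}$ and $\chi_2\oplus\chi_1\varepsilon^{1-p}$ have isomorphic reductions, but $X_1$ takes incongruent values on them. So $X_1$ has norm one and does not lie in $\mathcal O(\mathcal X^{\rm cris}_{1,\mu})$.
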